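# Sparse halves in graphs with a large forbidden clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Ma proved that every regular $K_4$-free graph has a half that is at least as sparse as the sparsest half of the Turán graph, and Reiher removed the regularity assumption. We prove the corresponding sharp theorem for $K_{r+1}$-free graphs, for every sufficiently large $r$. It holds for sets of $\lfloor\alpha n\rfloor$ vertices for every $\alpha\ge 1/2-c_0$, where $c_0>0$ is an absolute constant, and the extremal graph is unique. For $\alpha\ge 4/5$ we prove it for every $r\ge3$, which settles a conjecture of Keevash and Sudakov for all $r\ge5$. We also prove Sudakov's conjecture on making $K_{r+1}$-free graphs bipartite for all large $r$.

## 1. Introduction

Let $T_r(n)$ be the $r$-partite Turán graph. For $0<\alpha\le1$, write $\alpha r=k+\theta$ with $k=\lfloor\alpha r\rfloor$, and put
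$$\beta_r(\alpha)=\frac{\binom k2+k\theta}{r^2}.$$
If $n/r$ and $\alpha n$ are integers, the sparsest set of $\alpha n$ vertices of $T_r(n)$ spans exactly $\beta_r(\alpha)n^2$ edges. In particular,
$$\beta_r(1/2)=\frac{r-2}{8r}\quad(r\text{ even}),\qquad \beta_r(1/2)=\frac{(r-1)^2}{8r^2}\quad(r\text{ odd}).$$
We ask when every $n$-vertex $K_{r+1}$-free graph has $\lfloor\alpha n\rfloor$ vertices spanning at most $\beta_r(\alpha)n^2$ edges.

### Previous results

For $r\ge3$, the best results I know are the following.

* **Sparse halves.** Chung and Graham [6] and Erdős, Faudree, Rousseau and Schelp [7] conjectured the case $r=3$, $\alpha=1/2$, where the bound is $n^2/18$. Liu and Ma [13] proved it for regular graphs and Reiher [14] for all graphs, both with uniqueness of the extremal graph. I know of no sharp sparse-half theorem for any $r\ge4$.
* **Larger sets.** Keevash and Sudakov [12] proved the bound for $\alpha\ge1-1/(2r^2)$. They conjectured it for all $r\ge3$ and $\alpha\ge1-1/r$; see also [4].
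* **Bipartitions.** Sudakov [15] conjectured that, for $r\ge 3$, every $K_{r+1}$-free graph can be made bipartite by deleting at most $2\beta_r(1/2)n^2$ edges. He proved this for $r=3$, and Hu, Lidický, Martins, Norin and Volec [11] proved it for $r=5$; see [3] for a recent account. For $r=3$, Balogh, Buczek, Grzesik and Kuc [2] showed that the bipartition can be taken balanced, which also implies Reiher's bound.

### New results

**Theorem 1.** *There are absolute constants $c_0>0$ and $r_0$ such that the following holds for all $r\ge r_0$, all $\alpha\in[1/2-c_0,1]$ and all $n$. Every $K_{r+1}$-free graph $G$ on $n$ vertices has a set of $\lfloor\alpha n\rfloor$ vertices spanning at most $\beta_r(\alpha)n^2$ edges. Unless $r\mid n$ and $G\cong T_r(n)$, some such set spans strictly fewer.*

At $\alpha=1/2$ this is the Liu–Ma–Reiher theorem with $K_4$ replaced by any sufficiently large clique.

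**Theorem 2.** *The conclusion of Theorem 1 holds whenever $r\ge3$ and $\frac34+\frac1{4r}\le\alpha\le1$. It also holds for $r=3$, $\alpha\ge0.76$ and for $r=4$, $\alpha\ge0.783$. In particular, it holds for all $r\ge3$ and $\alpha\ge4/5$, and the Keevash–Sudakov conjecture is true for every $r\ge5$.*

For $K_4$-free graphs, this lowers the threshold $17/18$ of [12] to $0.76$.

**Theorem 3.** *For all sufficiently large $r$ and all $n$, every $K_{r+1}$-free graph $G$ on $n$ vertices has a bipartition with at most $2\beta_r(1/2)n^2$ edges inside the parts. Unless $r\mid n$ and $G\cong T_r(n)$, there is one with strictly fewer. If $r$ is odd, the sizes of the parts can also be required to differ by at most one.*

All three bounds are sharp. I have not computed $r_0$, and the sparse-half problem for $4\le r<r_0$ is not settled here.

Besides Turán's theorem, we use one external result.

**Haxell's theorem [10].** *Suppose the vertices of a graph of maximum degree at most $\Delta$ are partitioned into nonempty classes, each with at least $2\Delta$ vertices. Then some independent set contains a vertex from every class.*

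Several ideas are borrowed. The greedy partition in Section 3 is Erdős's degree majorization, as analysed by Füredi [9]. Its random version in Section 4 is the pivot algorithm of [1]. Section 5 uses the Caro–Wei random independent set [5] and a weighted form of Fajtlowicz's exchange argument [8]. Deducing bipartition bounds from $r$-partitions is the approach of [11].

## 2. Set-up

Let $G$ be a $K_{r+1}$-free graph on a set $V$ of $n$ vertices. **From now on, "adjacent", "neighbour", "clique" and "independent" refer to the complement of $G$, and every vertex is adjacent to itself.** An independent set is one whose distinct vertices are non-adjacent, so it has at most $r$ vertices.

Give each vertex mass $r/n$. We write $\#S$ for the cardinality of $S$, $|S|$ for its mass, and $\int f=\frac rn\sum_x f(x)$. Thus $|V|=r$. Sets are identified with their indicator functions. Let $N(x)$ be the neighbourhood of $x$, which contains $x$, and let $d(x)=|N(x)|$. Put
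$$h(f,g)=\Big(\frac rn\Big)^2\sum_x\sum_{y\in N(x)}f(x)g(y),\qquad h(f)=h(f,f),$$
$$\gamma(f)=\Big(\int f\Big)^2-h(f)=2\Big(\frac rn\Big)^2\sum_{xy\in E(G)}f(x)f(y).$$
The *deficiency* of $G$ is
$$\tau=h(V)-r=r(r-1)-\gamma(V).$$
By Turán's theorem, $\tau\ge0$, with equality exactly when $r\mid n$ and $G\cong T_r(n)$.

**Lemma 4 (rounding).**

(a) *If $f:V\to[0,1]$ and $\int f=\alpha r$, then some set $S$ of $\lfloor\alpha n\rfloor$ vertices has $\gamma(S)\le\gamma(f)$.*

(b) *If $g:V\to[-1,1]$, then some $g':V\to\{\pm1\}$ has $\gamma(g')\le\gamma(g)$. If $\int g=0$, the cardinalities of the two classes of $g'$ can be made to differ by at most one.*

*Proof.* The form $\gamma$ is affine in each coordinate, which gives the first claim of (b). It is also concave in each direction $1_x-1_y$. So, keeping the integral fixed and not increasing $\gamma$, we can move all coordinates but at most one to endpoints of the interval. In (a), set the remaining coordinate to $0$. In (b) with $\int g=0$, the remaining coordinate equals $0$, and we give it the better sign. ∎

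For $m=k+\theta$ with $k=\lfloor m\rfloor$, put $\Lambda=\Lambda(m)=k+\theta^2$. Then $m-\frac14\le\Lambda\le m$ and $m^2-\Lambda=2r^2\beta_r(m/r)$. For a real $m>1$ and an integer $r\ge m$, consider the following statement.

> $\mathrm{LD}(r,m)$: for every $K_{r+1}$-free graph with $\tau>0$ there is $f:V\to[0,1]$ with $\int f=m$ and $h(f)>\Lambda(m)$.

When $\tau=0$ there is clearly such an $f$ with $h(f)=\Lambda(m)$. Hence, by Lemma 4, $\mathrm{LD}(r,\alpha r)$ implies the conclusion of Theorem 1 for the pair $(r,\alpha)$.

We also use two standard facts. If $(w_1,\dots,w_\ell)$ is a uniformly random permutation of a fixed vector in $[-1,1]^\ell$, then for $i\ne j$ and any reals $a_1,\dots,a_\ell$,
$$\mathbb E\,w_iw_j=\frac{(\sum_s w_s)^2-\sum_s w_s^2}{\ell(\ell-1)},\qquad \operatorname{Var}\sum_sw_sa_s\le\frac{\ell}{\ell-1}\sum_sa_s^2. \tag{1}$$

## 3. Minimal counterexamples and the proof of Theorem 2

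Call $(r,m,G)$ a *minimal counterexample* if $r\ge m$ is the least integer for which $\mathrm{LD}(r,m)$ fails, and $G$ witnesses the failure.

**Lemma 5.** *In a minimal counterexample:*

(a) *if $j$ is an integer with $m\le j\le r$ and $U\subseteq V$ contains no independent set of $j+1$ vertices, then $|U|\le j$;*

(b) *$d(x)\ge1$ for every $x$.*

*Proof.* (a) Suppose $a=|U|/j>1$; in particular $j<r$. The graph $G[U]$ is $K_{j+1}$-free. If its deficiency with respect to $j$ is positive, take the function $f$ given by $\mathrm{LD}(j,m)$. In the normalization of $G$, the function $f/a$ has integral $m$ and $h(f/a)>\Lambda$, a contradiction.

Otherwise $U$ is a disjoint union of $j$ cliques of mass $a$. Every $y\in[0,a]^j$ with sum $m$ then gives an $f$ with $\int f=m$ and $h(f)\ge\sum y_i^2$. Start from $y=(1,\dots,1,\theta,0,\dots)$ and move a little mass from the last nonzero entry to the first. This gives $\sum y_i^2>\Lambda$, again a contradiction.

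(b) The set $U=V\setminus N(x)$ contains no independent set of $r$ vertices. If $m\le r-1$, apply (a). Otherwise write $m=r-1+t$ with $0<t\le1$, and suppose $a=|U|/(r-1)>1$. By Turán's theorem, $f_0=1_U/a$ has $\gamma(f_0)\le(r-1)(r-2)$. The function $f=f_0+t(1-f_0)$ has integral $m$. Since $\gamma(1-f_0)\ge0$, convexity gives
$$\gamma(f)\le(1-t)\gamma(f_0)+t\gamma(V)\le(r-1)(r-2)+2t(r-1)-t\tau<m^2-\Lambda.$$
So $h(f)>\Lambda$, a contradiction. ∎

**Proposition 6.** *$\mathrm{LD}(r,m)$ holds whenever $4m^2\ge(3r+1)\Lambda(m)$.*

*Proof.* The hypothesis persists when $r$ decreases, so consider a minimal counterexample.

Repeatedly choose a vertex of minimum degree in the remaining graph and remove its remaining neighbourhood. The chosen vertices are independent, so we obtain a partition $V_1,\dots,V_r$, padded with empty sets if necessary. Put
$$x_j=|V_j|,\qquad F_j=h\Big(V_j,\bigcup_{i\ge j}V_i\Big),\qquad c_j=h\Big(V_j,\bigcup_{i<j}V_i\Big),$$
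and let $Q_0=\sum(x_j-1)^2=\sum x_j^2-r$. By the greedy choice, $F_j\ge x_j^2$. Hence
$$\tau-Q_0=\sum_j(F_j+c_j-x_j^2)$$
is a sum of nonnegative terms, and
$$\sum_j\gamma(V_j)=\sum_j(x_j^2-F_j+c_j)\le\tau-Q_0 .$$
Lemma 5(b) gives $F_j+c_j\ge x_j$, so also $\sum_{x_j<1}x_j(1-x_j)\le\tau-Q_0$.

Now equalize the parts. For $x_j\ge1$ let $f_j=1_{V_j}/x_j$. Distribute the mass so released among the smaller parts. This gives nonnegative functions $f_1,\dots,f_r$, each of integral $1$, with $\sum f_j=1$. Filling a small part increases its $\gamma$ by at most $2x_j(1-x_j)+(1-x_j)^2$. Therefore $\Gamma=\sum\gamma(f_j)$ satisfies $\Gamma\le3\tau-2Q_0$. If $Q_0=0$, nothing was moved and $\Gamma\le\tau$. In either case $\Gamma<3\tau$.

We have $\sum h(f_j)=r-\Gamma$ and $\sum_{i\ne j}h(f_i,f_j)=\tau+\Gamma$. Let $w$ be a random permutation of the vector $(1,\dots,1,\theta,0,\dots,0)$ of length $r$ and sum $m$. Then $f=\sum w_jf_j$ has integral $m$. The hypothesis says that $(m^2-\Lambda)/(r-1)\ge\frac34\Lambda$, so
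$$\mathbb E\,h(f)=\frac\Lambda r(r-\Gamma)+\frac{m^2-\Lambda}{r(r-1)}(\tau+\Gamma)\ge\Lambda+\frac{\Lambda}{4r}(3\tau-\Gamma)>\Lambda .$$
This is a contradiction. ∎

*Proof of Theorem 2.* Since $\Lambda\le m$, Proposition 6 applies when $4\alpha r\ge3r+1$. For $r=3$ and $m=2+\theta$, its hypothesis reads $-4+16\theta-6\theta^2\ge0$, which holds on $[0.28,1]$. For $r=4$ and $m=3+\theta$, it reads $-3+24\theta-9\theta^2\ge0$, which holds on $[0.132,1]$. Finally, $\frac34+\frac1{4r}\le\frac45\le1-\frac1r$ for $r\ge5$. ∎

## 4. A random partition

Theorems 1 and 3 are proved by considering a sequence of counterexamples with $r\to\infty$. All asymptotic notation refers to such a sequence, and $n$ is unrestricted. This section provides the tool for showing that $\tau=o(r)$, and Section 5 describes graphs with $\tau=o(r)$. Since $\tau$ may tend to $0$, the errors in that description must be $o(\tau)$, not merely $o(1)$.

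Let $u_1,u_2,\dots$ be independent uniformly random vertices, and let $U_0=V$. If $u_{t+1}\in U_t$, make $N(u_{t+1})\cap U_t$ a new part and remove it from $U_t$ to get $U_{t+1}$. Otherwise let $U_{t+1}=U_t$. Almost surely this yields a partition $V_1,\dots,V_r$, again padded with empty sets. Put
$$h_{\rm in}=\sum_ih(V_i),\qquad h_{\rm out}=h(V)-h_{\rm in},\qquad Q=\mathbb E\sum_i(|V_i|-1)^2=\mathbb E\sum_i|V_i|^2-r.$$

**Lemma 7.**

(a) *We have $\mathbb E(h_{\rm in}+\frac12h_{\rm out})=r+Q$, $\ \mathbb E\,h_{\rm in}=r+2Q-\tau$, and $\mathbb E\sum\gamma(V_i)=\tau-Q$.*

(b) *For every $D\subseteq V$ and $0<\zeta<1/4$,*
$$h(D,V)\ge|D|-\sqrt{|D|Q},\qquad(1-4\zeta)\,h(D,V)\le|D|+2Q+\sqrt{|D|Q/\zeta}.$$

(c) *If $Q=o(r)$, then $\tau=o(r)$.*

*Proof.* Write $d_t(x)=|N(x)\cap U_t|$.

(a) Let $K=U_t\setminus U_{t+1}$. Given $U_t$, both $h(K,U_t)$ and $|K|^2$ have expectation $\frac1r\int_{U_t}d_t^2$. Summing over $t$ gives the first identity. The other two follow from $h_{\rm in}+h_{\rm out}=r+\tau$ and the definition of $\gamma$.

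(b) Put $q_t=\mathbb E\int_{U_t}(d_t-1)^2$. The nonempty parts contribute $\frac1r\sum_tq_t$ to $Q$, so $\sum_tq_t\le rQ$.

A vertex $x\in U_t$ is removed at the next step with probability $d_t(x)/r$. If $d(x)<1$, it follows that $\sum_t\mathbb P(x\in U_t)\ge r$. For such $x$ we also have $(d_t(x)-1)^2\ge(1-d(x))^2$ at all times. Hence $\int_{\{d<1\}}(1-d)^2\le Q$, and Cauchy–Schwarz gives the first inequality.

For the second, let $M_t=\mathbb E\,h(D\cap U_t,U_t)$, so that $M_0=h(D,V)$. An adjacent pair $(x,y)$ in $U_t$ is destroyed at the next step with probability at most
$$\frac{d_t(x)+d_t(y)}r\le\frac{4+(d_t(x)-2)^++(d_t(y)-2)^+}{r},$$
where $z^+=\max(z,0)$. Since $z(z-2)^+\le(z-1)^2$, we get $M_t-M_{t+1}\le(4M_0+2q_t)/r$. Therefore
$$M_t\ge(1-4t/r)M_0-2Q.$$
On the other hand, $M_t=\mathbb E\int_{D\cap U_t}d_t\le|D|+\sqrt{|D|q_t}$. Some integer $t\in[0,\zeta r]$ has $q_t\le Q/\zeta$, and this $t$ gives the claim.

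(c) Taking $D=V$ in (b) gives $(1-4\zeta)(r+\tau)\le r+o(r)$ for every fixed $\zeta$. ∎

## 5. Structure when $\tau=o(r)$

**Lemma 8.** *There are disjoint, possibly empty, cliques $A_1,\dots,A_r$ whose union has mass at least $r-102\tau$.*

*Proof.* Order $V$ randomly, and let $I_0$ be the set of vertices that come first in their own neighbourhood. This set is independent, and $\mathbb E\sum_{x\in I_0}w(x)=\int w/d$ for any function $w$. Taking $w=1$ gives $\int1/d\le r$, and so
$$\int\frac{(d-1)^2}d=\int d-2r+\int\frac1d\le\tau.$$
Thus $W=\{x:|d(x)-1|\ge1/4\}$ has mass at most $20\tau$.

Give each $x\in V'=V\setminus W$ the weight $2-d(x)\in(3/4,5/4)$. Let $I\subseteq V'$ be an independent set of maximum weight. Comparing it with $I_0\cap V'$ gives
$$\sum_{v\in I}(2-d(v))\ge\int_{V'}\frac{2-d}d\ge\int_{V'}(3-2d)\ge r-2\tau-3|W|.$$
Since $\#I\le r$, we get $\sum_{v\in I}d(v)\le r+2\tau+3|W|$.

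For $v\in I$, let $A_v$ be the set of vertices of $V'$ whose only neighbour in $I$ is $v$. This is a clique, because two non-adjacent vertices of $A_v$ could replace $v$ and increase the weight. Every vertex of $V'$ has a neighbour in $I$, so
$$2|V'|-\sum_{v\in I}|A_v|\le\sum_{v\in I}d(v).$$
Hence $\sum|A_v|\ge r-2\tau-5|W|\ge r-102\tau$. ∎

Along a sequence with $r\to\infty$ and $\tau>0$, call a partition $V=B\cup C_1\cup\dots\cup C_\ell$ *good* if, with $b=r-\ell$, the following hold.

* **(G1)** $0\le b=o(r)$.
* **(G2)** $|C_j|=1+o(1)$ and $|C_j\setminus N(x)|=o(1)$, uniformly in $j$ and $x\in C_j$.
* **(G3)** $\sum_j\gamma(C_j)=o(\tau)$.
* **(G4)** $R:=h(B)-2|B|+b\ge-o(\tau)$.

The key property is (G4). Up to the error term, Turán's theorem would give it if $B$ had independence number at most $b$.

**Lemma 9.** *If $0<\tau=o(r)$, there is a good partition with $b+|B|=O(\tau r^{1/10})$.*

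*Proof.* Take the cliques of Lemma 8, and let $Z$ be the set of uncovered vertices. Put $a_i=|A_i|$ and $c_i=h(A_i,V\setminus A_i)$. Since $r+\tau\ge\sum(a_i^2+c_i)$,
$$\sum_i\big((a_i-1)^2+c_i\big)\le\tau+2|Z|=O(\tau). \tag{2}$$
Let $\eta=((\tau+1)/r)^{1/30}=o(1)$. Relabel so that $A_1,\dots,A_\ell$ are the cliques with $(a_i-1)^2+c_i\le\eta^3$.

Start with $C_j=A_j$ for $j\le\ell$. If a vertex $x\notin A_1\cup\dots\cup A_\ell$ has $|A_j\setminus N(x)|\le\eta$ for some $j\le\ell$, add it to one such $C_j$. The remaining vertices form $B$.

By (2) and the inequality $a_i\le2+(a_i-1)^2$, we have $b+|B|=O(\tau/\eta^3)$. This is both $o(r)$ and $O(\tau r^{1/10})$, so (G1) holds.

Next, $|C_j\setminus A_j|(a_j-\eta)\le c_j$, so $|C_j\setminus A_j|\le2c_j\le 2\eta^3$. Each vertex of $C_j$ therefore has non-neighbours of mass at most $2\eta$ in $C_j$. Every non-adjacent pair in $C_j$ meets $C_j\setminus A_j$, so $\gamma(C_j)\le8\eta c_j$. This proves (G2) and (G3).

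For (G4), we choose a random independent set in $B$ and extend it into almost all of the cliques $A_1,\dots,A_\ell$.

*The random set.* For $x\in B$, put $n_x=\#(N(x)\cap B)$ and $d_B(x)=rn_x/n$. Order $B$ randomly, and let $J_0$ consist of the vertices $x$ that come first in $N(x)\cap B$. Form $J$ by keeping each $x\in J_0$ independently with probability $\min(1,2d_B(x))$. Then
$$\mathbb E\,\#J=\int_B\min(1/d_B,2)\ge\int_B(2-d_B)=2|B|-h(B). \tag{3}$$

Suppose that distinct $x,y$ lie in $J_0$ and $x$ precedes $y$. Then they are non-adjacent, $x$ is first in $(N(x)\cup N(y))\cap B$, and $y$ is first in $N(y)\cap B$. Since $x\notin N(y)$, this has probability at most $1/(n_xn_y)$. Allowing for both orders and for the thinning,
$$\mathbb P(x,y\in J)\le8(r/n)^2\qquad(x\ne y). \tag{4}$$

*Few cliques are blocked.* Call $j\le\ell$ *blocked* if $|A_j\setminus N(J)|<\eta/2$, where $N(J)=\bigcup_{x\in J}N(x)$. Fix $j$ and put $s(x)=|N(x)\cap A_j|$. By the definition of $B$, we have $s(x)<a_j-\eta$ for $x\in B$. If $j$ is blocked, then $\sum_{x\in J}s(x)>a_j-\eta/2\ge1/2$, and hence
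$$\sum_{x\in J}s(x)\sum_{y\in J\setminus\{x\}}s(y)\ge\frac\eta4 .$$
By (4), the left side has expectation at most $8h(B,A_j)^2\le8c_j^2$. So $j$ is blocked with probability at most $32c_j^2/\eta\le32\eta^2c_j$. By (2), the expected number of blocked indices is $o(\tau)$.

*The extension.* For each unblocked $j$, delete from $A_j\setminus N(J)$ the vertices $x$ with $|N(x)\setminus A_j|>\eta/8$. These have mass at most $8c_j/\eta\le\eta/4$, so the remaining set $A_j'$ has mass at least $\eta/4$. Haxell's theorem, applied to the adjacencies between different sets $A_j'$, gives an independent transversal of these sets. Its union with $J$ is independent. Therefore
$$\#J+\ell-\#\{\text{blocked }j\}\le r.$$
Taking expectations and using (3) gives (G4). ∎

For a good partition, put $\varepsilon_j=|C_j|-1$ and
$$\varepsilon=\sum_j\varepsilon_j=b-|B|,\qquad P=\sum_j\varepsilon_j^2,\qquad X=h(B,V\setminus B),\qquad Y=\sum_{i\ne j}h(C_i,C_j).$$
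We have $h(B)=R+b-2\varepsilon$ and $h(C_j)=|C_j|^2-\gamma(C_j)$. It follows that
$$h(B)+\sum_jh(C_j)=r+R+P+o(\tau), \tag{5}$$
$$\tau=R+P+2X+Y+o(\tau), \tag{6}$$
$$h(B,V)-|B|=R+X-\varepsilon. \tag{7}$$
By (6) and (G4), each of $R,P,X,Y$ is $O(\tau)$.

## 6. Proof of Theorem 1

If the theorem is false, there is a sequence of failures of $\mathrm{LD}(r,m)$ with $m\to\infty$ and $p:=m/r\ge1/2-o(1)$. Decreasing $r$ if necessary, we may take minimal counterexamples. By Proposition 6, we may assume $p<4/5$.

For any $f:V\to[0,1]$, put $\delta=(\int f-m)^+$. Increasing $f$, or scaling it down, so that its integral becomes $m$ shows that
$$h(f)\le\Lambda(1+\delta/m)^2\le\Lambda+2\delta+\delta^2/m. \tag{8}$$

### Step 1: $\tau=o(r)$

Take the random partition of Section 4, and form a set $S$ by including each part independently with probability $p$. Then $\mathbb E(|S|-m)^2\le r+Q$, so (8) gives $\mathbb E\,h(S)\le pr+o(r+Q)$. By Lemma 7(a),
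$$\mathbb E\,h(S)=\mathbb E(p\,h_{\rm in}+p^2h_{\rm out})\ge p\min(1,2p)(r+Q)=(1-o(1))\,p\,(r+Q).$$
Thus $Q=o(r)$, and Lemma 7(c) gives $\tau=o(r)$. Take a good partition from Lemma 9.

### Step 2: making all errors in the $C_j$ small

Put $t_j=|\varepsilon_j|+h(C_j,V\setminus C_j)$. We use $d\ge1$ twice. First, if $\varepsilon_j<0$, then
$$h(C_j,V\setminus C_j)\ge|C_j|-|C_j|^2\ge|\varepsilon_j|/2.$$
So the negative $\varepsilon_j$ have total absolute value at most $2(X+Y)$. Second, (7) gives $\varepsilon\le R+X$. Together these show that $\sum t_j=O(\tau)$.

Let $\rho=\min(\tau,\sqrt\tau)/\sqrt r$, which is both $o(1)$ and $o(\tau)$. Move every $C_j$ with $t_j>\rho$ into $B$. The number of sets moved is $O(\tau/\rho)=o(r)$. Moving $C_j$ changes $R$ by at least
$$h(C_j)-2|C_j|+1\ge-\gamma(C_j).$$
Hence the partition remains good. We keep the same notation for the new partition, which satisfies
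$$\sum t_j=O(\tau),\qquad\sum t_j^2=o(\min(\tau,\tau^2)). \tag{9}$$

### Step 3: topping up $B$

Let $W$ be the set of vertices $x$ that lie in some $C_j$ and have $|N(x)\setminus C_j|\ge1/3$. By (G2), $d\ge4/3-o(1)$ on $W$.

If $x,y$ are non-adjacent, then $V\setminus(N(x)\cup N(y))$ contains no independent set of $r-1$ vertices. Lemma 5(a) then gives $|N(x)\cup N(y)|\ge2$. For $x,y\in C_j\setminus W$, this union has mass at most $5/3+o(1)$. Hence each $C_j\setminus W$ is a clique.

These $\ell$ cliques have total mass $\ell+\varepsilon-|W|$, and $\ell\ge m$. A second application of Lemma 5(a) gives $|W|\ge\varepsilon$. So we can choose $u:V\to[0,1]$, supported on $W$, with $\int u=\varepsilon^+$. Define
$$g_0=1_B+u,\qquad g_j=(1-u)1_{C_j}\quad(1\le j\le\ell),\qquad\kappa=(-\varepsilon)^+ .$$
These functions sum to $1$, and $\int g_0=b+\kappa$. Write $\int g_j=1+z_j$ for $j\ge1$. Then $\sum z_j=-\kappa$. Also $|z_j|\le4t_j$, because $|W\cap C_j|\le3t_j$. By (9) and (G3),
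$$\sum_{j\ge1}h(g_j)=\ell-2\kappa+o(\tau). \tag{10}$$

Put
$$R'=h(g_0)-b-2\kappa,\qquad X'=h(g_0,1-g_0),\qquad Y'=\sum_{i\ne j,\ i,j\ge1}h(g_i,g_j).$$
Expanding $h(V)$ gives
$$\tau=R'+2X'+Y'+o(\tau). \tag{11}$$
Since $h(g_0)\ge h(B)$, we have $R'\ge R-2\varepsilon^+$. As $X',Y'\ge0$ and $\varepsilon=O(\tau)$, all of $R',X',Y',\kappa$ are $O(\tau)$.

We claim that
$$\Psi:=R'+X'+Y'/4\ge\tau/8-o(\tau). \tag{12}$$
If $\varepsilon\le0$, then $R'=R\ge-o(\tau)$, and (11) gives $4\Psi\ge\tau-o(\tau)$. If $\varepsilon>0$, then $\kappa=0$ and
$$R'+X'=\int g_0\,(d-1)\ge\varepsilon/3-o(\tau).$$
In this case $-R'\le2\varepsilon+o(\tau)$, so (11) gives
$$\tau\le2(R'+X')+2\varepsilon+Y'+o(\tau)\le8(R'+X')+Y'+o(\tau)\le8\Psi+o(\tau).$$
This proves (12).

### Step 4: choosing the set

Write $m=k+\theta$ as before. Let $(w_1,\dots,w_\ell)$ be a random permutation of the vector with $k-b$ entries $1$, one entry $\theta$, and all other entries $0$. Then $\sum w_j=m-b$ and $\sum w_j^2=\Lambda-b$. Consequently
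$$\mathbb E\,w_j=p+o(1),\qquad\mathbb E\,w_j^2=\frac{\Lambda-b}\ell=p+o(1),\qquad\mathbb E\,w_iw_j=p^2+o(1)\quad(i\ne j).$$
Let $f=g_0+\sum w_jg_j$, which takes values in $[0,1]$. By (10) and $p\ge1/2-o(1)$,
$$\begin{aligned}\mathbb E\,h(f)&=(R'+b+2\kappa)+2pX'+p^2Y'+(\Lambda-b-2p\kappa)+o(\tau)\\&\ge\Lambda+2(1-p)\kappa+\Psi-o(\tau).\end{aligned}$$

On the other hand, $\int f-m=\kappa+\sum w_jz_j$. This quantity is always $O(\tau)$, and its mean is $(1-p)\kappa+o(\tau)$. By (1) and (9), its variance is $o(\tau^2)$. Since $\tau^2/m=o(\tau)$, inequality (8) gives
$$\mathbb E\,h(f)\le\Lambda+2(1-p)\kappa+o(\tau).$$
Hence $\Psi\le o(\tau)$, which contradicts (12) because $\tau>0$. ∎

## 7. Proof of Theorem 3

A function $g:V\to\{\pm1\}$ defines a bipartition with $(n/2r)^2(\gamma(V)+\gamma(g))$ edges of $G$ inside the parts. By Lemma 4(b), when $\tau>0$ it suffices to find $g:V\to[-1,1]$ with
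$$h(g)-\Big(\int g\Big)^2>r-\tau\qquad(r\text{ even}), \tag{13}$$
$$\int g=0\quad\text{and}\quad h(g)>r-1-\tau\qquad(r\text{ odd}). \tag{14}$$
When $\tau=0$, we get equality by giving each sign to $\lfloor r/2\rfloor$ Turán classes, and the value $0$ to the remaining class if $r$ is odd.

Suppose there is a sequence of graphs with $r\to\infty$ and $\tau>0$ for which no such $g$ exists. We may assume that the parity of $r$ is fixed. Taking $g=0$ shows that $\tau\le r$.

### Even $r$

Take any partition $V_1,\dots,V_r$, and put $\Gamma=\sum\gamma(V_i)$. Let $g$ be $+1$ on a random set of $r/2$ parts and $-1$ on the others. Since (13) fails,
$$\tau-r\le\mathbb E\,\gamma(g)=\Gamma-\frac{\gamma(V)-\Gamma}{r-1}=-r+\frac{r\Gamma+\tau}{r-1}.$$
Thus $\Gamma\ge(1-2/r)\tau$ for every partition. Lemma 7(a) now gives $Q\le2\tau/r\le2$, and Lemma 7(c) gives $\tau=o(r)$.

Take the good partition of Lemma 9, and apply Lemma 7(b) with $D=B$ and $\zeta=r^{-1/4}$. Since $|B|=O(\tau r^{1/10})$ and $Q\le2\tau/r$, we obtain $h(B,V)=|B|+o(\tau)$. By (7) and (G4),
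$$|\varepsilon|=R+X+o(\tau).$$

Let $a=1+\varepsilon/\ell=1+o(1)$ be the average mass of the sets $C_j$. Choose an integer $s\equiv\ell\pmod2$ that minimizes the absolute value of $\mu=|B|-sa$. Then $|\mu|\le a$ and $s=o(r)$. Because $r$ is even, $s=b$ was an admissible choice, so also
$$|\mu|\le\big||B|-ba\big|=|\varepsilon|r/\ell.$$
Multiplying the two bounds on $|\mu|$ gives $\mu^2\le R+X+o(\tau)$.

Let $\sigma\in\{\pm1\}^\ell$ be uniformly random subject to $\sum\sigma_j=-s$, and let $g=1_B+\sum\sigma_j1_{C_j}$. Then $\mathbb E\sigma_j=o(1)$ and $\mathbb E\sigma_i\sigma_j=o(1)$ for $i\ne j$. By (5),
$$\mathbb E\,h(g)=r+R+P+o(\tau).$$
Also $\mathbb E\int g=\mu$, so (1) gives $\mathbb E(\int g)^2\le\mu^2+P+o(\tau)$. Using (6),
$$\mathbb E\Big[h(g)-\Big(\int g\Big)^2\Big]\ge r-X-o(\tau)\ge r-\tau/2-o(\tau).$$
So some $g$ satisfies (13), a contradiction.

### Odd $r$

Take the random partition of Section 4, and let $g$ give its parts independent uniform signs. By Lemma 7(a), $\mathbb E\,h(g)=r+2Q-\tau$ and $Q\le\tau\le r$. The average value $\nu=\frac1r\int g$ satisfies $\mathbb E\nu^2=(r+Q)/r^2\le2/r$.

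The function $g'=(g-\nu)/(1+|\nu|)$ takes values in $[-1,1]$, has integral $0$, and differs from $g$ by at most $2|\nu|$ everywhere. Hence $|h(g')-h(g)|\le4|\nu|h(V)\le8r|\nu|$. Since (14) fails for $g'$, taking expectations gives $Q=O(\sqrt r)$. Thus $\tau=o(r)$, and we take the good partition of Lemma 9.

Choose $j_0$ minimizing $\lambda_j=|C_j|^2+2h(C_j,V\setminus C_j)$. Since $|\varepsilon|\le b+|B|=O(\tau r^{1/10})$, averaging gives
$$\lambda_{j_0}\le1+\frac{2\varepsilon+P+2X+2Y}\ell=1+o(\tau).$$

We now construct $g=1_B+\sum\sigma_j1_{C_j}$. Start with $\sigma_{j_0}=0$, and order the other indices randomly. Assign $+1$ to an initial segment, a value in $[-1,1]$ to the next index $j_1$, and $-1$ to the rest, so that $\int g=0$. This is possible because $|B|=o(r)$. By (G2), the position of $j_1$ is always $(1/2+o(1))\ell$.

Next move $\sigma_{j_1}$ towards the nearer of $\pm1$, changing $\sigma_{j_0}$ so as to keep $\int g=0$. Stop when one of the two values reaches $\pm1$. If $\sigma_{j_0}$ does so first, then $|\sigma_{j_1}|=1-o(1)$ by (G2). In either case,
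$$\sum_j(1-\sigma_j^2)h(C_j)\le|C_{j_0}|^2.$$

The cross terms of $h(g)$ that involve $C_{j_0}$ sum to at least $-2h(C_{j_0},V\setminus C_{j_0})$. For distinct $i,j\ne j_0$, we have $\mathbb E\sigma_j=o(1)$ and $\mathbb E\sigma_i\sigma_j=o(1)$ uniformly. So the other cross terms have total expectation $o(\tau)$. By (5) and (G4),
$$\mathbb E\,h(g)\ge r+R+P-\lambda_{j_0}-o(\tau)\ge r-1-o(\tau).$$
So some $g$ satisfies (14), a contradiction. ∎
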